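\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{\mathbf b}
\newcommand{\Lb}{\underline L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\lin}{{\mathrm{lin}}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Stability and shock formation for Friedmann universes]{Stability and inevitable shock formation for Friedmann universes on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

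\begin{abstract}
We determine the future of small, smooth, compactly supported, spherically symmetric perturbations of the flat Friedmann solutions of the Einstein--Euler equations with $p=K\rho$ and no cosmological constant. For $0<K<1/3$ the perturbations decay and the spacetime is future geodesically complete. For $1/3\le K<1$ every nontrivial perturbation of small enough amplitude forms a shock, and the lifespan is given asymptotically by a radiation field. The radiation-dominated universe is therefore the borderline case, and it is unstable.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}

A small sound wave steepens at a rate proportional to its amplitude. One therefore expects it to stay smooth only if the amplitude is integrable in time. In one space dimension there is no decay, and shocks form \cite{Lax}. In three dimensions dispersion gives the rate $t^{-1}$, which is just too slow. John \cite{John85} proved blow-up of small radial solutions of a model equation, and John \cite{John87} and H\"ormander \cite{Hor} bounded the lifespan from below in terms of the radiation field. Christodoulou \cite{Chr} and Christodoulou--Miao \cite{CM} described shock formation in fluids, for data satisfying a compression condition.

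Klainerman, Wang, Yang and Yu \cite{KWYY} recently removed that condition for irrotational Euler flow. Their observation is that compression need not be assumed. The radiation field of nontrivial compactly supported data always has a compressive part. This part is visible in the solution at an intermediate time, and from then on it drives a Riccati equation along a sound ray.

In cosmology, expansion is a second source of decay, while self-gravitation amplifies long waves. For the flat Friedmann (FLRW) solutions of the Einstein--Euler equations with $p=K\rho$ there are two cases.
\begin{enumerate}
\item[I.] With a positive cosmological constant the expansion accelerates, and the solutions are future stable for $0<K<1/3$ \cite{RodS,Sp12}.
\item[II.] Without a cosmological constant the expansion decelerates. This case includes the radiation era $K=1/3$, in which shocks have been predicted on physical grounds \cite{PT}.
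\end{enumerate}
We are concerned with the second case. The closest earlier results are the following.
\begin{enumerate}
\item On a \emph{fixed} expanding background, Speck \cite{Sp13} obtained small-data shock formation for $K=1/3$ from conformal invariance and \cite{Chr}. On fixed decelerating tori, Fajman, Maliborski, Ofner, Oliynyk and Wyatt \cite{FMOOW} found a transition between stability and shock formation. The stable side is proved in \cite{FOOW}, and Ofner--Oliynyk \cite{OO} proved shock formation in plane symmetry on the other side.
\item For the \emph{coupled} system, Rendall--St\aa hl \cite{RS} proved breakdown for plane-symmetric data with large gradients. The simulations of Marshall \cite{Mar} indicate that small Gowdy-symmetric perturbations of FLRW on $\mathbb T^3$ form shocks for every $K$. Smith \cite{Smith} notes the absence of shock formation theorems in spherical symmetry, and mentions forthcoming work of Anderson and Luk on stable shock formation for Einstein--Euler.
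\item Decelerating FLRW solutions are known to be stable for some other matter models. Bernhardt--Fajman--Wyatt \cite{BFW} treat polytropic fluids on $\mathbb T^3$. Taylor \cite{Tay} treats massless Vlasov matter on $\R^3$ in spherical symmetry, where dispersion helps.
\end{enumerate}
Taylor's theorem raises the question whether FLRW on $\R^3$ is also stable for a perfect fluid with $p=K\rho$; compare \cite{Mar}. We answer this question in spherical symmetry, for compactly supported perturbations and every $0<K<1$. The answer is yes exactly when $K<1/3$.

\subsection{Set-up}
We consider
\[
\mathrm{Ric}-\tfrac12\mathrm{Scal}\,\bg=(\rho+p)\,\bu^\flat\otimes\bu^\flat+p\,\bg,\qquad p=K\rho,\quad 0<K<1,
\]
and use the constants
\[
c=\sqrt K,\quad \nu=\frac2{1+3K},\quad \beta=1-\nu=\frac{3K-1}{3K+1},\quad \kappa=\nu(1+\nu),\quad \wp=\frac{1-K}{2c}.
\]
Note that $-1<\beta<1/2$, $\kappa<6$ and $c\nu<1$. In conformal time $t\ge1$ the FLRW solution is
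\[
\bar\bg=a^2(-dt^2+dx^2),\qquad a=t^\nu,\qquad \bar\rho=3\nu^2t^{-2}a^{-2}.
\]

We slice a spherically symmetric solution orthogonally to the fluid and write its area radius as $R=ar$. With $\xi=r/t$ and $D=\p_t+V\p_r$,
\begin{equation}\label{metric}
\begin{gathered}
\bg=a^2\big(-N^2dt^2+\Gamma^{-2}(dr-Vdt)^2+r^2g_{\mathbb S^2}\big),\\
\bu=(aN)^{-1}D,\qquad \rho=\bar\rho\,e^{(1+K)\phi},
\end{gathered}
\end{equation}
where
\begin{equation}\label{coef}
N=e^{-K\phi},\quad V=Nv+\nu\xi(N-1),\quad \Gamma^2=1+2\nu\xi v+v^2-2\kappa\xi\,m/t .
\end{equation}
The unknowns $\phi$, $v$, $m$ are the perturbations of the density, of the rate of change of $R$, and of the enclosed mass. We extend $\phi$ evenly and $v,m$ oddly to $r<0$, and identify odd functions with radial vector fields on $\R^3$. As shown in Section \ref{app1}, the Einstein--Euler equations are equivalent to
\begin{equation}\label{sys}
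\begin{aligned}
D\phi+N\dv v&=\frac{3\nu}t(1-N),\\
Dv+KN\Gamma^2\nabla\phi&=-\frac\nu tNv-\frac\kappa{t^2}Nm+\frac{3\nu^2\xi}{2t}\big(1+K-N-Ke^\phi\big),\\
\p_tm&=\frac{1+\beta}tm-e^\phi v+\nu\xi\Big(\frac{K+e^{(1+K)\phi}}{1+K}-e^\phi\Big),
\end{aligned}
\end{equation}
together with the constraint
\begin{equation}\label{con}
(1+K)\dv m=e^{(1+K)\phi}-1 .
\end{equation}

Let $m_0,v_0$ be smooth radial vector fields supported in $\{|x|\le r_0\}$, where $r_0\ge1$, with $\|m_0\|_{H^{19}}+\|v_0\|_{H^{18}}\le1$. We prescribe
\begin{equation}\label{data}
m=\ve m_0,\qquad v=\ve v_0\qquad\text{at }t=1,
\end{equation}
and determine $\phi$ from \eqref{con}. Every small spherically symmetric perturbation on such a slice which agrees with FLRW outside a ball has this form. We write
\[
X=(\phi,\,v,\,m/t),
\]
and let $T_\ve$ be the lifespan of the smooth solution on $\R^3$ with $\Gamma>0$. A \emph{sound ray} is an integral curve of the first of the two vector fields
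\[
L=D+cN\Gamma\p_r,\qquad \Lb=D-cN\Gamma\p_r .
\]

\subsection{The radiation field and the predicted lifespan}
Let $X^\lin$ solve the linearization of \eqref{sys}--\eqref{con} at $X=0$, with data $(m_0,v_0)$. The function $\psi^\lin=t^{-\beta}r\phi^\lin$ solves a form of Bardeen's equation \cite{Bar},
\begin{equation}\label{lin}
\begin{gathered}
(\p_t^2-K\p_r^2)\psi^\lin=\kappa t^{-2}\psi^\lin,\\
(\psi^\lin,\p_t\psi^\lin)|_{t=1}=\big(r\dv m_0,\ r\dv(m_0-v_0)\big).
\end{gathered}
\end{equation}
We put $z^\lin=(\p_t-c\p_r)\psi^\lin$ and define the radiation field by
\[
F(q)=\lim_{t\to\infty}z^\lin(t,ct+q).
\]
Proposition \ref{rad} shows that $F$ attains a positive maximum unless $m_0=v_0=0$. We then set
\begin{equation}\label{tau}
\tau_*=\frac1{\wp\max F},\qquad s(t)=\int_1^t\frac{dt'}{a(t')}=\int_1^t(t')^{\beta-1}dt' .
\end{equation}
Outgoing waves have amplitude $\ve/a$, and the predicted shock time is given by $\ve s(t)=\tau_*$. Observe that $s(\infty)<\infty$ if and only if $K<1/3$.

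Let $q_*$ be a maximum point of $F$. Fix $t_0\ge1$ with $ct_0/2+q_*\ge2$ and $\nu(c+r_0/t_0)<1$. Let $r=\Upsilon(t)$ be the sound ray through $(t_0,ct_0+q_*-1)$. The \emph{exterior lifespan} $T^e_\ve$ is the largest time for which the solution extends smoothly to
\[
D^+=\{t_0\le t<T^e_\ve,\ r\ge\Upsilon(t)\}.
\]

\subsection{Main theorem and strategy of the proof}
\begin{theorem}[Main Theorem]\label{main}
Consider the Einstein--Euler equations with the data \eqref{data}.
\begin{enumerate}
\item Let $0<K<1/3$. There are $\ve_0,C>0$, depending only on $K$ and $r_0$, such that for $0<\ve\le\ve_0$ the solution is global and
\[
|X|+|\nabla X|\le C\ve/a(t).
\]
The spacetime is future causally geodesically complete.
\item Let $1/3\le K<1$ and $(m_0,v_0)\ne0$. For all sufficiently small $\ve>0$ we have $T_\ve\le T^e_\ve<\infty$, and
\begin{equation}\label{life}
\lim_{\ve\to0}\ve s(T_\ve)=\lim_{\ve\to0}\ve s(T^e_\ve)=\tau_* .
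\end{equation}
A shock forms at $T^e_\ve$. More precisely, $|X|\le C\ve/a(t)$ in $D^+$, and there is a sound ray along which, as $t\to T_\ve^e$, the expansion $\nabla_\mu\bu^\mu$ tends to $-\infty$ and the infinitesimal distance to neighboring rays tends to zero. The maximal globally hyperbolic development is future null geodesically incomplete.
\end{enumerate}
\end{theorem}

\begin{remark}
For $K=1/3$, \eqref{life} says $\ve\log T_\ve\to\tau_*$. For $K>1/3$ it says $\ve T_\ve^\beta\to\beta\tau_*$. No sign or non-degeneracy condition is imposed on the data.
\end{remark}

\begin{remark}
We do not claim that $T_\ve=T^e_\ve$, and we prove nothing about perturbations without symmetry.
\end{remark}

\subsubsection{Strategy of the proof}
The passage from the radiation field to compression, and from compression to a shock, is the idea of \cite{KWYY}. The use of a corrected transversal derivative as the Riccati variable comes from there and from Wang \cite{Wang}. In \cite{KWYY} the lower bound on the lifespan and the exterior estimates are taken from \cite{John87,Hor} and \cite{CM}. These results do not apply to a self-gravitating fluid, so we prove substitutes.

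\subsubsection*{Step 1: Energy estimate}
The term $\kappa t^{-2}\psi$ in \eqref{lin} is the Jeans term. It has the bad sign and is critical for scaling. We control it by working one derivative below the energy and using the Poincar\'e inequality inside the sound cone. The argument closes because $\kappa<2\pi$.

\subsubsection*{Step 2: An exact Riccati equation}
The ingoing derivative of $\log R+\frac{1-K}{2(1+K)}\log\rho$ satisfies an exact Riccati equation along sound rays, in which no other derivative of the solution acts as a source. Subtracting its background value and terms of order zero gives a quantity $z\approx\ve z^\lin$ with
\[
Lz=\wp\,t^{\beta-1}z^2+\text{error}
\]
near the sound cone.

\subsubsection*{Step 3: Decay behind the cone}
We integrate the same equation along rays which pass through the center, in the spirit of John's weighted estimates \cite{John79}. Together with Step 1 this shows that only the region near the cone matters. Global existence for $K<1/3$ follows.

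\subsubsection*{Step 4: Compression and the lower bound}
At a large intermediate time $t_1$, the quantity $z/\ve$ is close to $F$. After that time it follows the model equation. Hence the solution exists on all of $\R^3$ while $\ve s\le\tau<\tau_*$.

\subsubsection*{Step 5: The shock}
In $D^+$ the Riemann invariants control $X$ without any bound on its derivatives. The Riccati equation is therefore valid until $z$ blows up.

\subsection{Organization of the paper}
Section \ref{prel} contains the energy estimate and the properties of $F$. Section \ref{geom} derives the transport equations, and Section \ref{decay} proves the decay estimates. Theorem \ref{main} is proved in Section \ref{proof}. Two calculations are deferred to Section \ref{app}.

\section{Preliminary control of the solutions}\label{prel}
Constants denoted by $C$, or implicit in $\les$, depend only on $K$ and $r_0$ unless we say otherwise. We put
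\[
\Omega=\{t\ge1,\ |r|\le ct+r_0\},\qquad \ell=1+r_0+ct-r,\qquad \cB(t)=\|\nabla X(t)\|_{L^\infty}.
\]
On $\Omega$ we have $1\le\ell\les t$ and $|\xi|\les1$.

We fix $\delta_0=\delta_0(K,r_0)>0$ small. In particular, $|X|\le\delta_0$ implies that $N,\Gamma\in[\frac12,2]$, that $Lr\in[c/2,2c]$, and that $\Lb r\le-c/2$. The symbol $\cO_j$ denotes a smooth function of $(\xi,X)$, defined for $|X|\le\delta_0$, which vanishes to order $j$ at $X=0$. On $\R^3$ we read $\xi$ as $x/t$.

\begin{proposition}\label{local}
Let $\ve$ be small.
\begin{enumerate}
\item The solution is unique, spherically symmetric and supported in $\Omega$, and it satisfies \eqref{con}. If $T<\infty$, $|X|\le\delta_0$ and $\nabla X$ is bounded on $[1,T)$, then $T<T_\ve$.
\item For each fixed $t_1$ and small $\ve$, we have $T_\ve>t_1$ and $X=\ve X^\lin+O(\ve^2)$ in $C^2([1,t_1]\times\R^3)$.
\item The uniqueness and continuation statements in (1) also hold in $D^+$.
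\end{enumerate}
\end{proposition}
\begin{proof}
The system \eqref{sys} is symmetric hyperbolic on $\R^3$, with symmetrizer $\mathrm{diag}(K\Gamma^2,1,1)$, and it is invariant under $O(3)$. Its speeds at $X=0$ are $0,\pm c$. The defect $\mathcal C$ in \eqref{con} satisfies $\p_t\mathcal C=(1+\beta)\mathcal C/t$. Hence (1) and (2) follow from the standard local theory \cite[Chapter 2]{Maj}. For $r>0$ the radial system has the speeds $Lr$, $0$, $\Lb r$. The largest of them is the speed of $\Upsilon$, so $D^+$ is a domain of determinacy, which gives (3).
\end{proof}

\begin{proposition}\label{energy}
If $|X|\le\delta_0$ on $[1,T]$, then on that interval
\[
\|X(t)\|_{H^{18}}\le C\ve t^\beta\exp\Big(C\int_1^t\cB\Big).
\]
Moreover $\|X^\lin(t)\|_{H^{18}}\le Ct^\beta$ for all $t\ge1$.
\end{proposition}
\begin{proof}
Put $w=v-m/t$. Since $3K\nu=1+\beta$, equations \eqref{sys} and \eqref{con} give
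\begin{equation}\label{wsys}
\begin{aligned}
D\phi+N\dv w&=\tfrac\beta t\phi+\tfrac1t\cO_2,\\
Dw+KN\Gamma^2\nabla\phi&=\tfrac\beta tw-\tfrac\kappa{t^2}m-\tfrac1tV\cdot\nabla m+\tfrac1t\cO_2,\\
\p_tm&=\tfrac\beta tm-w+\cO_2 .
\end{aligned}
\end{equation}
The linear part of this system yields \eqref{lin}.

The field $m$ is a gradient, so \eqref{con} gives $\|\nabla m\|_{H^{18}}\les\|\phi\|_{H^{18}}$. Integrating \eqref{con} in $r$ gives $\|\nabla m\|_\infty\les\|\phi\|_\infty$. By the support property, $\|m\|_{L^2}\les t\|\phi\|_{L^2}$ and $\|X\|_\infty\les t\cB$. Hence
\[
\cE^2=\sum_{|\gamma|\le18}\int K\Gamma^2|\p^\gamma\phi|^2+|\p^\gamma w|^2\,dx\approx\|X\|_{H^{18}}^2 .
\]
The functions $V$, $N-1$ and $\Gamma^2-1$ are of type $\cO_1$. Their first space and time derivatives are therefore $O(\cB)$, and their $H^{18}$ norms are $O(\cE)$. The terms $t^{-1}\cO_2$ and $t^{-1}V\cdot\nabla m$ are $O(\cB\cE)$ in $H^{18}$. The usual symmetric energy estimate, with the Moser commutator inequality, now gives
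\begin{equation}\label{E1}
\cE'\le\Big(\frac\beta t+C\cB+\frac C{t^2}\Big)\cE+\frac C{t^2}\|m\|_{L^2}.
\end{equation}

It remains to control the last term. A radial field $f$ supported in $\{|x|\le ct+r_0\}$ has the potential $\nabla^{-1}f=-\int_r^\infty f\,dr$, supported in the same ball. The first Dirichlet eigenvalue of the ball gives
\[
\|\nabla^{-1}f\|_{L^2}\le\pi^{-1}(ct+r_0)\|f\|_{L^2}.
\]
By \eqref{con}, the second equation of \eqref{wsys} can be written as
\[
\p_tw+K\nabla\dv m=\tfrac\beta tw-\tfrac\kappa{t^2}m+f,\qquad |f|\les\cB|X| .
\]
Apply $\nabla^{-1}$ and let $\cE_0^2=K\|m\|_{L^2}^2+\|\nabla^{-1}w\|_{L^2}^2$. In $(\cE_0^2)'$ the terms $\langle m,w\rangle$ and $\langle\nabla^{-1}w,\dv m\rangle$ cancel. Also
\[
|\langle\nabla^{-1}m,\nabla^{-1}w\rangle|\le\frac{t+r_0/c}{2\pi}\,\cE_0^2,\qquad \|\nabla^{-1}f\|_{L^2}+\|\cO_2\|_{L^2}\les t\cB\cE .
\]
Therefore
\begin{equation}\label{E0}
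\cE_0'\le\Big(\frac{\beta+\kappa/2\pi}t+\frac C{t^2}\Big)\cE_0+Ct\cB\cE .
\end{equation}
Since $\kappa/2\pi<1$, \eqref{E1} and \eqref{E0} show that, for a large constant $C_1$, the quantity $\mathcal A=t^{-\beta}(\cE+C_1\cE_0/t)$ satisfies $\mathcal A'\le C(\cB+t^{-2})\mathcal A$. This proves the first claim. The same argument without the nonlinear terms proves the second.
\end{proof}

We shall combine this with the radial Sobolev inequality \cite{Str}
\begin{equation}\label{sob}
\langle r\rangle|X|\les\|X\|_{H^2}.
\end{equation}

\begin{proposition}\label{rad}
The functions $z^\lin$ and $F$ are bounded and continuous, $F(q)\to0$ as $|q|\to\infty$, and
\begin{equation}\label{conv}
|z^\lin(t,ct+q)-F(q)|\le C/t\qquad(t\ge1,\ q\in\R).
\end{equation}
If $(m_0,v_0)\ne0$, then $\max F>0$.
\end{proposition}
\begin{proof}
We drop the superscript. By Proposition \ref{energy} and \eqref{sob}, $\psi$ is bounded in $L^\infty(dr)\cap L^2(dr)$, uniformly in $t$. Since $(\p_t+c\p_r)z=\kappa t^{-2}\psi$, the limit $F$ exists and \eqref{conv} holds. Clearly $F=0$ for $q\ge r_0$. For large negative $q$, the line $r=ct+q$ enters $\Omega$ at a time comparable to $|q|$, so $|F(q)|\les|q|^{-1}$.

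Since $\psi$ is odd, $-2c\,\p_r\psi(t,r)=z(t,r)+z(t,-r)$. For $r\ge0$ the last term is $O(1/t)$. Hence
\[
\psi(t,ct+q)\longrightarrow\frac1{2c}\int_q^\infty F\qquad(t\to\infty),
\]
and the limit belongs to $L^2(dq)$ by Fatou's lemma.

Suppose that $F\le0$. Then the limit is monotone and square integrable, so $F\equiv0$. By \eqref{conv} and the support property,
\[
\int(\p_t\psi)^2+K(\p_r\psi)^2\,dr=\int z^2\,dr\les1/t .
\]
Take the Fourier transform in $r$, with frequency $\eta\neq0$, and let $\mathcal G=|\p_t\hat\psi|^2+K\eta^2|\hat\psi|^2$. By \eqref{lin}, $|\p_t\mathcal G|\le\kappa(c|\eta|t^2)^{-1}\mathcal G$. Thus $\mathcal G(t,\eta)\ge e^{-\kappa/(c|\eta|)}\mathcal G(1,\eta)$. Letting $t\to\infty$ gives $\mathcal G(1,\cdot)=0$. So $\dv m_0=\dv v_0=0$, and smooth radial fields with zero divergence vanish.
\end{proof}

\section{Acoustical geometry and transport equations}\label{geom}
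Let $\bn=a^{-1}\Gamma\p_r$ be the radial unit vector orthogonal to $\bu$. Put
\[
\cL=\bu+c\bn=(aN)^{-1}L,\quad \underline\cL=\bu-c\bn,\quad \Phi=\frac{\log\rho}{1+K},\quad E=e^{(1+K)\phi/2}.
\]
Let $M$ be the Misner--Sharp mass, given in \eqref{mass}. Label the sound rays by their position $r_1$ at a fixed time. Their infinitesimal distance in the rest frame of the fluid is $\bb=a\Gamma^{-1}\p r/\p r_1$.

\begin{proposition}\label{exact}
The function $y=\underline\cL\big(\log R+\frac{1-K}2\Phi\big)$ satisfies
\begin{gather}
\cL y=y^2+y\,\cL\log(R\sqrt\rho)+\frac K{R^2}+(1+3K)\Big(\frac{1-K}4\rho-\frac M{R^3}\Big),\label{ric}\\
\cL\log(\bb R\sqrt\rho)=-y .\label{beq}
\end{gather}
\end{proposition}
The proof is given in Section \ref{app2}. In the rest of this section we assume $|X|\le\delta_0$. Regarding $\Gamma$ as a function of $(\xi,v,m/t)$, we define the Riemann invariants
\[
I=\theta+c\phi,\qquad \underline I=\theta-c\phi,\qquad \theta=\int_0^v\frac{dv'}{\Gamma(\xi,v',m/t)}=v+\cO_2 .
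\]

\begin{lemma}\label{riem}
The functions $rL(m/t)$, $rLI$ and $r\Lb\,\underline I$ are of type $\cO_1$. Moreover,
\begin{equation}\label{Ieq}
L(t^{-\beta}rI)=t^{-\beta}\big(-(c+\xi)\underline I-\kappa\xi\,m/t+\cO_2\big).
\end{equation}
\end{lemma}
\begin{proof}
The claim for $m/t$ follows from the last equation of \eqref{sys} and from \eqref{con}, which expresses $\p_rm+2m/r$ through $\phi$. Since $rL\xi=\xi(Lr-\xi)$, we get $rL\theta=r\Gamma^{-1}Lv+\cO_2$. Next,
\[
\Gamma^{-1}Lv+cL\phi=\Gamma^{-1}(Dv+KN\Gamma^2\p_r\phi)+c(D\phi+N\p_rv).
\]
By \eqref{sys}, therefore,
\begin{align*}
rLI&=-2cv+\xi\big(-\nu v+c(1+\beta)\phi-\kappa m/t\big)+\cO_2\\
&=(\beta\xi-c)I-(c+\xi)\underline I-\kappa\xi\,m/t+\cO_2 .
\end{align*}
As $Lr=c+\cO_1$, this gives \eqref{Ieq}. The claim for $\underline I$ follows from $\underline I(t,r)=-I(t,-r)$.
\end{proof}

We now define the nonlinear counterpart of $z^\lin$. Let
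\begin{equation}\label{Y}
Y=\frac{Ry}E=\frac1E\Big(\nu\xi+v-c\Gamma+\frac{1-K}{2N}(r\Lb\phi-3\nu\xi)\Big).
\end{equation}
This is smooth for $r\in\R$ and equals $\beta\xi-c$ on FLRW. Put
\begin{equation}\label{zdef}
z=\frac{2t^{-\beta}}{1-K}\Big(Y+c-\beta\xi-(1-c\nu\xi)I-c\kappa\xi\,m/t\Big).
\end{equation}

\begin{proposition}\label{zprop}
For $r\in\R$, with $\psi=t^{-\beta}r\phi$,
\begin{gather}
t^\beta z=(NE)^{-1}r\Lb\phi-(c+\beta\xi)\phi+\cO_2,\label{zexp}\\
Lz=\kappa t^{-2}\psi+\frac{\mathcal Q}r,\qquad \mathcal Q=\frac{1-K}2NE\,t^\beta z^2+\cO_1z+t^{-\beta}\cO_2 .\label{zeq}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{coef}, $\Gamma=1+\nu\xi v-\kappa\xi m/t+\cO_2$. Inserting this in \eqref{Y} and using $\frac{1-K}2+\frac{1+K}2\beta=K\nu$ gives \eqref{zexp}. In particular, the linearization of $z$ is $z^\lin$.

We have $\sqrt\rho=E\sqrt{\bar\rho}$, and $a^2\sqrt{\bar\rho}$ is a constant multiple of $t^{-\beta}$. Hence \eqref{ric} and \eqref{mass} give
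\[
rLY=NE\,Y^2+(2Lr-\beta\xi)Y+K-\beta\xi^2+\cO_1 .
\]
Therefore $\zeta=Y+c-\beta\xi$ satisfies
\[
rL\zeta=NE\,\zeta^2+(\beta\xi+\cO_1)\zeta+\cO_1 .
\]
The two further terms subtracted in \eqref{zdef} are of type $\cO_1$. By Lemma \ref{riem}, so are their images under $rL$. Consequently
\[
rLz=\frac{1-K}2NE\,t^\beta z^2+\cO_1z+t^{-\beta}G(\xi,X)
\]
for some $G$ of type $\cO_1$, which does not depend on the solution.

To find the linear part $G_1$ of $G$, differentiate this identity in $\ve$ at $\ve=0$. By \eqref{lin}, $G_1(\xi)X^\lin=\kappa\xi^2\phi^\lin$. The three components of $X^\lin$ can be prescribed freely at any point $r\ne0$ of the initial slice, since $r_0$ is arbitrary. Thus $G=\kappa\xi^2\phi+\cO_2$, which is \eqref{zeq}.
\end{proof}

By reflection, $\underline z(t,r)=-z(t,-r)$ satisfies an equation of the form \eqref{zeq} along $\Lb$, and $t^\beta\underline z=(NE)^{-1}rL\phi+(c-\beta\xi)\phi+\cO_2$.

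\section{Decay and comparison estimates}\label{decay}
We first recover the solution from $z$.

\begin{lemma}\label{rec}
Assume $|X|\le\delta_0$, and let $\mathsf z=t^\beta(|z|+|\underline z|)$. In $\Omega\cap\{r\ge0\}$,
\begin{equation}\label{rec1}
r|\nabla X|\les\mathsf z+|X|,\qquad |\p_r(r\phi)|\les\mathsf z+|X|^2 .
\end{equation}
If the solution is defined for $0\le r\le r'$, then at each time
\begin{equation}\label{rec2}
\sup_{0\le r\le r'}|X|\les\sup_{0\le r\le r'}\mathsf z .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{zexp},
\begin{align*}
t^\beta(\underline z-z)&=2c(\Gamma E^{-1}r\p_r\phi+\phi)+\cO_2,\\
t^\beta(\underline z+z)&=2(NE)^{-1}rD\phi-2\beta\xi\phi+\cO_2 .
\end{align*}
The first identity gives $r|\p_r\phi|\les\mathsf z+|X|$, and then the second bound in \eqref{rec1}. The second identity and \eqref{sys} give $r|\dv v|\les\mathsf z+|\phi|+|X|^2$. Together with \eqref{con} this proves \eqref{rec1}.

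Now integrate $\p_r(r\phi)$, $\p_r(r^2v)$ and $\p_r(r^2m)$ from $r=0$, in this order. We obtain $\sup|X|\les\sup\mathsf z+\sup|X|^2$. This implies \eqref{rec2} if $\delta_0$ is small.
\end{proof}

Fix $\bar\tau>0$. Since $t^\beta=1+\beta s(t)$, on the set $\{\ve s(t)\le\bar\tau\}$ we have
\begin{equation}\label{small}
\ve t^\beta\le1+\bar\tau,\qquad \sup\ve t^{\beta-\delta}\to0\ \text{ as }\ve\to0,\text{ for each }\delta>0 .
\end{equation}

\begin{proposition}\label{dec}
For every $A\ge1$ there are $C_A,\ve_A>0$, depending only on $K,r_0,\bar\tau,A$, with the following property. Suppose that
\[
\ve\le\ve_A,\qquad T<T_\ve,\qquad \ve s(T)\le\bar\tau,\qquad \int_1^T\cB\le A .
\]
Then in $\Omega\cap\{t\le T\}$ the function $\ell$ varies by at most a factor $C_A$ along each sound ray, and
\begin{gather}
|X|\le C_A\ve t^{\beta-1},\qquad |z|\le C_A\ve\ell^{-4/3},\label{d1}\\
\cB(t)\le Ct^{\beta-1}\sup_r|z(t,r)|+C_A\ve t^{\beta-5/4}.\label{d2}
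\end{gather}
The constant $C$ in \eqref{d2} is independent of $A$.
\end{proposition}
\begin{proof}
We make the bootstrap assumptions
\begin{equation}\label{boot}
|X|\le\delta_0,\qquad |z|\le B\ve\ell^{-1}\quad\text{in }\Omega .
\end{equation}
They hold at $t=1$ if $B\ge1$ is large and $\ve$ is small. Below, $C_A$ is independent of $B$, and $\ve$ is small in terms of $A$ and $B$.

\emph{Step 1: bounds for $X$.} Proposition \ref{energy} and \eqref{sob} give
\begin{equation}\label{s1}
\|X\|_{H^{18}}\le C_A\ve t^\beta,\qquad |X|\le C_A\ve t^\beta\langle r\rangle^{-1}.
\end{equation}
For $|r|\le ct/2$ we have $\ell\ge ct/2$. Using \eqref{rec2} there and \eqref{s1} elsewhere, we find
\begin{equation}\label{s2}
|X|\le C_AB\ve t^{\beta-1}.
\end{equation}
This improves the first assumption in \eqref{boot}. On unit balls we have the interpolation inequality
\begin{equation}\label{interp}
\|X\|_{C^j}\les\|X\|_{C^0}^{1-j/16}\|X\|_{H^{18}}^{j/16},\qquad j=1,2.
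\end{equation}
In particular, $\|X\|_{C^2}\le C_AB\ve t^{\beta-7/8}\le1$.

\emph{Step 2: decay of $\psi$.} For $r\ge0$, \eqref{rec1}, \eqref{boot} and \eqref{s2} give $|\p_r\psi|\le CB\ve/\ell$. Also $\|\psi\|_{L^2(dr)}\le C_A\ve$ by \eqref{s1}. Averaging over $[r,r+d]$, where $0<d\le\ell/2$, yields
\[
|\psi(t,r)|\le CdB\ve/\ell+C_Ad^{-1/2}\ve .
\]
Take $d=\frac12(\ell/B)^{2/3}$. Since $\psi$ is odd, we obtain
\begin{equation}\label{s3}
|\psi(t,r)|\le C_AB^{1/3}\ve\,\ell(t,|r|)^{-1/3}\quad\text{in }\Omega .
\end{equation}

\emph{Step 3: the rays.} Follow the sound ray backward from a point of $\Omega$ at which $\ell=\ell_0$. It stays in $\Omega$ until it reaches either $r=-(ct+r_0)$, where $z=0$, or $t=1$, where $|z|\les\ve$. Since $X$ vanishes outside $\Omega$, we have $|X|\le\cB\ell$. Thus
\[
|L\log\ell|=|c-Lr|/\ell\les\cB .
\]
Hence $\ell$ is comparable to $\ell_0$ on the ray, up to a factor $C_A$, and $t\ge\ell_0/C_A$ there. If the ray reaches $t=1$, then $\ell_0\le C_A$.

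\emph{Step 4: integration of \eqref{zeq}.} By \eqref{zexp} and \eqref{sys}, $t^\beta|z|\les|r|\cB+|X|$. For $|r|\ge1$, \eqref{small}, \eqref{s1} and \eqref{s2} therefore give
\[
|\mathcal Q/r|\le(C\cB+C_Ar^{-2})|z|+C_AB^2\ve^2t^{\beta-2}|r|^{-1}.
\]
The function $\mathcal Q=r(Lz-\kappa t^{-2}\psi)$ vanishes at $r=0$. For $|r|\le1$, its expression in \eqref{zeq} then gives
\[
|\mathcal Q/r|\le\sup_{|r|\le1}|\p_r\mathcal Q|\les t^{-\beta}\|X\|_{C^2}^2\le C_AB^2\ve^2t^{\beta-7/4}.
\]
Using \eqref{small} with $\delta=1/4$, we conclude that
\begin{equation}\label{s4}
|Lz|\le(C\cB+C_A\langle r\rangle^{-2})|z|+\kappa t^{-2}|\psi|+\ve t^{-3/2}\langle r\rangle^{-1}.
\end{equation}

As $Lr\ge c/2$, the coefficient of $|z|$ has integral at most $C_A$ along the ray. The last term is at most $C\ve t^{-4/3}\langle r\rangle^{-7/6}$, and so contributes $C_A\ve\ell_0^{-4/3}$.

For the middle term we use \eqref{s3}. Where $r\ge0$, we have $\ell(t,|r|)\ge\ell_0/C_A$ and $\int t^{-2}dt\le C_A/\ell_0$. Where $r\le0$, the time $t$ is comparable to $\ell_0$, and $\ell(t,|r|)$ increases at a rate at least $c$. Hence $\int\ell(t,|r|)^{-1/3}dt\le C_A\ell_0^{2/3}$ on that part. Each part contributes at most $C_AB^{1/3}\ve\ell_0^{-4/3}$. Gr\"onwall's inequality gives
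\[
|z|\le C_AB^{1/3}\ve\ell^{-4/3}.
\]
Choosing $B$ with $C_AB^{1/3}\le B/2$ closes the bootstrap and proves \eqref{d1}.

\emph{Step 5: the gradient.} By \eqref{rec2} and \eqref{d1}, $|X|\le C_A\ve t^{\beta-4/3}$ for $|r|\le ct/2$. Then \eqref{interp} gives $|\nabla X|\le C_A\ve t^{\beta-5/4}$ for $|r|\le ct/4$ and $t\ge4/c$. For $t\le 4/c$ this bound follows from \eqref{s1}. For $|r|\ge ct/4$ we use \eqref{rec1} and \eqref{d1}. This proves \eqref{d2}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
\subsection{Global existence for $K<1/3$}
Here $\beta<0$, so $\ve s(t)\le\ve/|\beta|\le1$ for all $t$. Apply Proposition \ref{dec} with $A=\bar\tau=1$. As long as $\int_1^t\cB\le1$, it gives $|X|+\cB\les\ve t^{\beta-1}$, and hence $\int_1^t\cB\les\ve$. By continuity and Proposition \ref{local}, the solution is global and satisfies the stated bound.

Consider a future-directed causal geodesic $\gamma$, and put $e=-\bg(\dot\gamma,\bu)$. By Section \ref{app1}, the principal expansion rates of $\bu$ are $a^{-1}(\nu/t+\p_rv)$ and $a^{-1}(\nu/t+v/r)$. Its acceleration is $-Ka^{-1}\Gamma\p_r\phi$. Therefore
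\[
\dot e=-\bg(\nabla_{\dot\gamma}\bu,\dot\gamma)\le C\cB e^2/a,\qquad \dot t=e/(aN).
\]
Thus $d\log e/dt\le C\cB$, and $e$ is bounded. Causal curves have bounded coordinate speed, so an inextendible geodesic reaches $t=\infty$. Its affine length $\int aNe^{-1}dt$ is infinite. This proves part (1).

\subsection{Formation of compression}
From now on $\beta\ge0$, $(m_0,v_0)\ne0$ and $\bar\tau=2\tau_*$. Constants may depend on the data. Let $\Theta(\sigma,Z_0)$ solve
\[
\p_\sigma\Theta=\wp\sin^2\Theta,\qquad \Theta(0,Z_0)=\arctan Z_0 .
\]
Then $\tan\Theta=Z_0/(1-\wp\sigma Z_0)$. If $Z_0>0$, then $\Theta$ is strictly increasing and passes through $\pi/2$ at $\sigma=1/(\wp Z_0)$.

\begin{proposition}\label{comp}
Let $W\ge1$ and $t_1\ge1+2W/c$, and let $\ve$ be small in terms of $W$ and $t_1$. Consider a sound ray defined for $t_1\le t\le T$, where $\ve s(T)\le\bar\tau$. Suppose that along it
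\[
1\le\ell\le W,\qquad |X|\le W\ve t^{\beta-1}.
\]
Put $q=r(t_1)-ct_1$ and $\vartheta=\arctan(z/\ve)$. Then, along the ray,
\begin{gather}
|L\vartheta-\wp\,\ve t^{\beta-1}\sin^2\vartheta|\le C_Wt^{-2},\label{th1}\\
|\vartheta(t)-\Theta(\ve s(t),F(q))|\le C_W/t_1+C_{W,t_1}\ve .\label{th2}
\end{gather}
\end{proposition}
\begin{proof}
On the ray, $r=ct+O(W)$ and $r\ge ct/2$. Also $|\psi|\les W\ve$, and $|X|\le C_W/t$ by \eqref{small}. Hence \eqref{zeq} gives, for $Z=z/\ve$,
\[
|LZ-\wp\,\ve t^{\beta-1}Z^2|\le C_Wt^{-2}(1+Z^2).
\]
Dividing by $1+Z^2$ gives \eqref{th1}. By Proposition \ref{local}(2) and \eqref{conv},
\[
Z(t_1)=F(q)+O(1/t_1)+O_{t_1}(\ve).
\]
Moreover $\ve s(t_1)=O_{t_1}(\ve)$. Gr\"onwall's inequality in the variable $\sigma=\ve s(t)\le\bar\tau$ now gives \eqref{th2}.
\end{proof}

\subsection{Lower bound on the lifespan}
Fix $0<\tau<\tau_*$. For $0\le\sigma\le\tau$ and all $q$, we have $|\Theta(\sigma,F(q))|<\pi/2$ and $|\tan\Theta|\le\|F\|_\infty/(1-\tau/\tau_*)$. Put
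\[
Z_\tau=\frac{\|F\|_\infty}{1-\tau/\tau_*}+\|z^\lin\|_\infty+1,\qquad A=CZ_\tau\tau+2,
\]
where $C$ is the constant in \eqref{d2}. Suppose that $T<T_\ve$, $\ve s(T)\le\tau$ and $\int_1^T\cB\le A$. We claim that, for small $\ve$,
\begin{equation}\label{claim}
|z|\le Z_\tau\ve\qquad\text{for }t\le T .
\end{equation}

By \eqref{d1}, this holds where $\ell\ge\ell_1$, for some $\ell_1=\ell_1(A)$. By Proposition \ref{dec}, the backward ray from any other point of $\Omega$ satisfies the two hypotheses of Proposition \ref{comp}, with $W=W(A)$. Choose $t_1$ large in terms of $W$ and $\tau$, and then $\ve$ small. The claim follows from \eqref{th2} for $t\ge t_1$, and from Proposition \ref{local}(2) for $t\le t_1$.

Now \eqref{d2}, \eqref{claim} and \eqref{small} give
\[
\int_1^T\cB\le CZ_\tau\tau+C_A\int_1^T\ve t^{\beta-5/4}dt\le A-1
\]
for small $\ve$. By continuity and Proposition \ref{local}, $\ve s(T_\ve)>\tau$. Thus
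\begin{equation}\label{lower}
\liminf_{\ve\to0}\ve s(T_\ve)\ge\tau_* .
\end{equation}

\subsection{Shock formation}
The next bounds do not require any control of $z$.

\begin{lemma}\label{ext}
There is $W$ such that, for small $\ve$, in $D^+\cap\Omega\cap\{\ve s\le\bar\tau\}$,
\[
\ell\le W,\qquad |X|\le W\ve t^{\beta-1},\qquad |\underline z|\le W\ve .
\]
\end{lemma}
\begin{proof}
By Proposition \ref{energy} and \eqref{sob}, there is $C_0$ with $|X^\lin|\le C_0t^{\beta-1}$ for $r\ge ct/2$. We make the bootstrap assumption $|X|\le C_1\ve t^{\beta-1}$ in $D^+$, where $C_1$ is a large multiple of $C_0$. On any fixed interval $[t_0,t_1]$ it holds with the constant $2C_0$, for small $\ve$.

The assumption gives $|L\ell|\les C_1\ve t^{\beta-1}$. Hence $\ell\le W_1$ in $D^+$, where $W_1$ is independent of $t_1$. Below, $C'$ denotes constants which depend on $C_1$ and $W_1$ but not on $t_1$. We take $t\ge t_1\ge t_0+4W_1/c$.

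Integrating \eqref{con} inward from $r=ct+r_0$ gives $|m|\le C'\ve t^{\beta-1}$. Next, $\Lb\ell\ge c$. So a backward integral curve of $\Lb$ reaches $r=ct+r_0$ within time $W_1/c$, and it stays in $D^+$. Lemma \ref{riem} then gives $|\underline I|\le C'\ve t^{\beta-2}$. By \eqref{Ieq} and \eqref{small},
\[
|L(t^{-\beta}rI)|\le C'\ve t^{-2}.
\]
Integrate from $t_1$ and use $|X|\les|I|+|\underline I|+|m|/t$. We obtain
\[
|X|\le(CC_0+C'/t_1)\,\ve t^{\beta-1}.
\]
This improves the bootstrap assumption once $C_1$ and then $t_1$ are chosen large.

On the same curves of $\Lb$, the reflected form of \eqref{zeq} gives
\[
|\Lb\,\underline z|\le C'(\underline z^2+|\underline z|+\ve).
\]
Since $\underline z=0$ on $r=ct+r_0$ and the curves have time length at most $W_1/c$, we get $|\underline z|\le C'\ve$ for small $\ve$. For $t\le t_1$ this bound follows from Proposition \ref{local}(2).
\end{proof}

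Fix $\tau\in(\tau_*,\bar\tau)$, so that $\Theta(\tau,F(q_*))>\pi/2$. Choose $t_1$ large and then $\ve$ small. The point $(t_1,ct_1+q_*)$ lies in $D^+$, because $\Upsilon(t_1)=ct_1+q_*-1+O_{t_1}(\ve)$. By Lemma \ref{ext}, Proposition \ref{comp} applies to the ray through this point. If $\ve s(T^e_\ve)>\tau$, then \eqref{th2} gives $\vartheta>\pi/2$ when $\ve s=\tau$, which is impossible. Hence
\begin{equation}\label{upper}
\limsup_{\ve\to0}\ve s(T^e_\ve)\le\tau_* .
\end{equation}

We now locate the singularity. By Lemma \ref{ext}, \eqref{rec1} and Proposition \ref{local}(3), $z$ is unbounded in $D^+$. Label the rays in $D^+\cap\Omega$ by their position at time $t_1$, which ranges over a compact interval. By \eqref{th1}, $\vartheta$ is Lipschitz in $t$, uniformly in the label. It therefore extends continuously to $t=T^e_\ve$ as a function of time and label. By \eqref{th2}, it stays away from $-\pi/2$. Hence $\vartheta(T^e_\ve)=\pi/2$ on some ray.

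On that ray $\pi/2-\vartheta\le C(T_\ve^e-t)$. Thus there is $c_\ve>0$ such that, for $t$ near $T^e_\ve$, both $z$ and $y$ are at least $c_\ve/(T^e_\ve-t)$. Equation \eqref{beq} now gives $\bb\to0$. Also $\underline\cL\Phi\to+\infty$, while $\cL\Phi$ is bounded because $\underline z$ is. Consequently
\[
\nabla_\mu\bu^\mu=-\bu\Phi=-\tfrac12(\cL\Phi+\underline\cL\Phi)\longrightarrow-\infty .
\]
By uniqueness, $T_\ve\le T^e_\ve$. Together with \eqref{lower} and \eqref{upper}, this proves \eqref{life}.

\subsection{Geodesic incompleteness}
Suppose that the maximal globally hyperbolic development $\mathcal M$ is future null geodesically complete. Each point of $D^+$ is reached from $\{t=1\}$ by an ingoing radial null geodesic lying in $D^+\cup\{t\le t_0\}$. Normalize its initial tangent to be $\bu-\bn$. Following the geodesic with the same initial conditions in $\mathcal M$, for the same affine length, defines a smooth map $\iota:D^+\to\mathcal M$.

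We claim that $\iota$ is a local isometry which preserves $\rho$ and $\bu$. By the maximality of $\mathcal M$, this holds near $t=t_0$ and for $r>t+r_0$. Suppose that it holds for $t<t'$, where $t'<T^e_\ve$. By continuity it holds for $t\le t'$. The spacetime $\mathcal M$ is spherically symmetric, and $\Gamma>0$ on the image of the slice $t=t'$. We can therefore introduce the coordinates of Section \ref{app1} near the image of the compact part $r\le t'+r_0+1$ of this slice. In these coordinates $\mathcal M$ is a solution of \eqref{sys} with the same data at $t'$. By Proposition \ref{local}(3), the claim holds slightly beyond $t'$. This proves the claim.

Consider now the geodesics which end in $D^+\cap\Omega$, and write their tangent as $e(\bu-\bn)$. Until they enter $D^+\cap\Omega$, they lie in a bounded part of the FLRW region or of $\{t\le t_0\}$. There their affine length, $e$ and $1/e$ are uniformly bounded. At entry,
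\[
\dot R=e(\nu\xi+v-\Gamma)=e\big(\nu\xi-1+O(\ve)\big),
\]
which is below a negative constant by the choice of $t_0$. The null Raychaudhuri equation gives $\ddot R=-\frac12R(\rho+p)e^2\le0$. Since $R$ is positive and bounded, the total affine lengths are uniformly bounded.

Thus $\iota(D^+\cap\Omega)$ is relatively compact in $\mathcal M$, and $\nabla_\mu\bu^\mu$ is bounded on it. This contradicts the blow-up proved above, and completes the proof of Theorem \ref{main}.\qed

\section{Appendix}\label{app}
\subsection{Derivation of \eqref{sys}}\label{app1}
On the quotient by the rotations, define $\alpha$, $k$, $U$, $\Gamma$, $M$ by
\[
[\bu,\bn]=\alpha\bu-k\bn,\qquad U=\bu R,\qquad \Gamma=\bn R,\qquad 2M/R=1+U^2-\Gamma^2 .
\]
Thus $\alpha$ is the acceleration of the fluid, and $k$, $U/R$ are its radial and tangential expansion rates. Where $\Gamma>0$, the Einstein--Euler equations are equivalent to the equations of Misner and Sharp \cite{MS}:
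\begin{gather}
\bu\Phi=-k-2U/R,\qquad \alpha=-K\bn\Phi,\label{MS1}\\
\bu U=\alpha\Gamma-M/R^2-\tfrac12pR,\qquad \bn U=k\Gamma,\label{MS2}\\
\bu M=-\tfrac12pR^2U,\qquad \bn M=\tfrac12\rho R^2\Gamma .\label{MS3}
\end{gather}

The second equation of \eqref{MS1} says that $e^{K\Phi}\bu^\flat$ is closed. We define $t$ by
\[
a(t)\,\bar\rho(t)^{K/(1+K)}dt=-e^{K\Phi}\bu^\flat,
\]
and put $r=R/a$. Up to rescaling, this is the gauge of \cite{LL}. Define $v$ and $m$ by
\begin{equation}\label{mass}
U=\nu\xi+v,\qquad M=\tfrac12a^3\bar\rho\big(\tfrac13r^3+(1+K)r^2m\big).
\end{equation}
This gives \eqref{metric} and \eqref{coef}, as well as $k=a^{-1}(\nu/t+\p_rv)$. The equation for $\bn M$ becomes \eqref{con}. The equations for $\bu\Phi$, $\bu U$ and $\bu M$ become the three equations of \eqref{sys}.

Conversely, take a solution of \eqref{sys}--\eqref{con} and define $\bg,\bu,\rho$ by \eqref{metric}. The metric is smooth at the center, since $\Gamma^2=1+O(r^2)$ is even and $V$ is odd. The choice of $N$ gives $\alpha=-K\bn\Phi$, and the equations for $\bu U$, $\bu M$ and $\bn M$ hold. Applying $\bu$ to $\Gamma^2=1+U^2-2M/R$ gives $\bu\Gamma=\alpha U$. Applying $[\bu,\bn]$ to $R$ then gives $\bn U=k\Gamma$. The equation for $\bu\Phi$ now follows from the first equation of \eqref{sys}.

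\subsection{Proof of Proposition \ref{exact}}\label{app2}
Put $h=U/R$, $g=\Gamma/R$ and $\mu=M/R^3$, so that $g^2-h^2=R^{-2}-2\mu$. Equations \eqref{MS2} and \eqref{MS3} give
\begin{align*}
\bu h&=\alpha g-h^2-\mu-\tfrac K2\rho,& \bn h&=(k-h)g,\\
\bu g&=(\alpha-g)h,& \bn g&=kh-g^2+\mu-\tfrac12\rho .
\end{align*}
Hence
\begin{equation}\label{c1}
\cL(Kh-cg)=(cg-h)(Kk+c\alpha)+(1-K)cgh+\frac K{R^2}-4K\mu+\frac{K(1-K)}2\rho .
\end{equation}

The Raychaudhuri equation for $\bu$ is
\[
\bu(k+2h)+k^2+2h^2=\bn\alpha+\alpha^2+2g\alpha-\tfrac{1+3K}2\rho .
\]
Inserting $\bu h$, and applying $[\bu,\bn]$ to $\Phi$, we obtain respectively
\begin{align*}
\bu k-\bn\alpha&=\alpha^2-k^2+2\mu-\tfrac{1+K}2\rho,\\
\bu\alpha&=K\bn(k+2h)+K\alpha(k+2h)-k\alpha .
\end{align*}
Therefore $j=k-\alpha/c$ satisfies
\begin{equation}\label{c2}
\cL j=-(k+c\alpha)j-2c(gk+h\alpha-gh)+2\mu-\tfrac{1+K}2\rho .
\end{equation}

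By \eqref{MS1}, $y=Kh-cg-\frac{1-K}2j$. Combining \eqref{c1} and \eqref{c2} gives
\[
\cL y=-(k+c\alpha)y+\frac K{R^2}+(1+3K)\Big(\frac{1-K}4\rho-\mu\Big).
\]
Again by \eqref{MS1},
\[
\cL\log(R\sqrt\rho)=cg-Kh-\tfrac{1+K}2(k+\alpha/c)=-y-(k+c\alpha).
\]
These two identities prove \eqref{ric}. Finally, $[L,\bb\bn]=0$ by the definition of $\bb$, and $[\cL,\bn]=\alpha\cL-(k+c\alpha)\bn$. Hence $\cL\log\bb=k+c\alpha$, which gives \eqref{beq}.\qed

\begin{thebibliography}{99}
\bibitem{Bar} Bardeen, J. M. \emph{Gauge-invariant cosmological perturbations.} Phys. Rev. D 22 (1980), 1882--1905.
\bibitem{BFW} Bernhardt, L., Fajman, D. and Wyatt, Z. \emph{Nonlinear stability of Einstein--de Sitter universes.} arXiv:2607.09326.
\bibitem{Chr} Christodoulou, D. \emph{The formation of shocks in 3-dimensional fluids.} EMS, Z\"urich, 2007.
\bibitem{CM} Christodoulou, D. and Miao, S. \emph{Compressible flow and Euler's equations.} International Press, 2014.
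\bibitem{FMOOW} Fajman, D., Maliborski, M., Ofner, M., Oliynyk, T. and Wyatt, Z. \emph{Phase transition between shock formation and stability in cosmological fluids.} arXiv:2405.03431.
\bibitem{FOOW} Fajman, D., Ofner, M., Oliynyk, T. and Wyatt, Z. \emph{Stability of fluids in spacetimes with decelerated expansion.} arXiv:2501.12798.
\bibitem{Hor} H\"ormander, L. \emph{Lectures on nonlinear hyperbolic differential equations.} Springer, 1997.
\bibitem{John79} John, F. \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions.} Manuscripta Math. 28 (1979), 235--268.
\bibitem{John85} John, F. \emph{Blow-up of radial solutions of $u_{tt}=c^2(u_t)\Delta u$ in three space dimensions.} Mat. Apl. Comput. 4 (1985), 3--18.
\bibitem{John87} John, F. \emph{Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data.} Comm. Pure Appl. Math. 40 (1987), 79--109.
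\bibitem{KWYY} Klainerman, S., Wang, Q., Yang, S. and Yu, P. \emph{Inevitable shock formation for 3-D compressible Euler flows.} arXiv:2608.09843.
\bibitem{LL} Lasky, P. and Lun, A. \emph{Generalized Lema\^itre--Tolman--Bondi solutions with pressure.} Phys. Rev. D 74 (2006), 084013.
\bibitem{Lax} Lax, P. \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations.} J. Math. Phys. 5 (1964), 611--613.
\bibitem{Maj} Majda, A. \emph{Compressible fluid flow and systems of conservation laws in several space variables.} Springer, 1984.
\bibitem{Mar} Marshall, E. \emph{Instability of slowly expanding FLRW spacetimes.} arXiv:2502.08095.
\bibitem{MS} Misner, C. and Sharp, D. \emph{Relativistic equations for adiabatic, spherically symmetric gravitational collapse.} Phys. Rev. 136 (1964), B571--B576.
\bibitem{OO} Ofner, M. and Oliynyk, T. \emph{Sharp lifespan results for plane-symmetric fluids on decelerated spacetimes.} arXiv:2609.38118.
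\bibitem{PT} Pen, U.-L. and Turok, N. \emph{Shocks in the early universe.} Phys. Rev. Lett. 117 (2016), 131301.
\bibitem{RS} Rendall, A. and St\aa hl, F. \emph{Shock waves in plane symmetric spacetimes.} Comm. Partial Differential Equations 33 (2008), 2020--2039.
\bibitem{RodS} Rodnianski, I. and Speck, J. \emph{The nonlinear future stability of the FLRW family of solutions to the irrotational Euler--Einstein system with a positive cosmological constant.} J. Eur. Math. Soc. 15 (2013), 2369--2462.
\bibitem{Smith} Smith, M. \emph{Shell crossing and the dynamical formation of thin shells in the collapse of self-gravitating relativistic dust.} arXiv:2611.22970.
\bibitem{Sp12} Speck, J. \emph{The nonlinear future stability of the FLRW family of solutions to the Euler--Einstein system with a positive cosmological constant.} Selecta Math. 18 (2012), 633--715.
\bibitem{Sp13} Speck, J. \emph{The stabilizing effect of spacetime expansion on relativistic fluids with sharp results for the radiation equation of state.} Arch. Ration. Mech. Anal. 210 (2013), 535--579.
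\bibitem{Str} Strauss, W. \emph{Existence of solitary waves in higher dimensions.} Comm. Math. Phys. 55 (1977), 149--162.
\bibitem{Tay} Taylor, M. \emph{Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein--massless Vlasov system with spatial topology $\R^3$.} J. Math. Phys. 65 (2024).
\bibitem{Wang} Wang, Q. \emph{On global dynamics of 3-D irrotational compressible fluids.} arXiv:2407.13649.
\end{thebibliography}
\end{document}
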